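\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Rmk}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathbf{P}^2}
\newcommand{\CPb}{\overline{\mathbb{C}\mathbf{P}}{}^2}

\title{Knotting the standard torus in $\CP$ by equivariant fiber sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many smoothly embedded tori in $\CP$ such that each is
topologically isotopic to the boundary of a solid torus in a ball, and no two are
related by a diffeomorphism. So the smooth unknotting problem for tori has a
negative answer in $\CP$. The same holds in every connected sum of copies of
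$\CP$. The tori are the branch sets of involutions on exotic copies of
$\CP\#3\CPb$. We identify the quotients of these involutions with the help of
twist spun knots, and we determine the topological type of the tori by computing
the equivariant intersection forms of their exteriors.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:1}

Let $X$ be a smooth simply connected 4--manifold. A closed orientable surface in
$X$ is called \emph{standard} if it bounds a smooth handlebody in a ball. The
complement of such a surface has fundamental group $\Z$. The unknotting problem
asks whether every surface with this group is isotopic to a standard one. In the
smooth category, the strongest kind of counterexample is a surface which is
topologically isotopic to a standard one but not smoothly so.

Most exotic surfaces in $\CP$ come from complex curves. The rim surgery of
Fintushel and Stern \cite{FS} was adapted to plane curves by Finashin \cite{Fi}.
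Kim \cite{K} combined it with Zeeman's twist spinning and obtained exotic copies
of the curves of every degree $d\ge3$; see also Kim and Ruberman \cite{KR}.
Miyazawa \cite{Mi} knotted the conic, and these examples are topologically
standard by Conway and Orson \cite{CO}. In all of this work a surface with a
nonzero gauge theoretic invariant is modified so that the invariant is multiplied
by a factor. A standard surface of positive genus provides no such invariant to
start from.

Topologically standard tori which are smoothly knotted were found by Hoffman and
Sunukjian \cite{HS} in certain manifolds with $b_2\ge|\sigma|+6$, and by Torres
\cite{To} in further indefinite manifolds. In $S^4$ there are nonorientable
examples, due to Finashin, Kreck and Viro \cite{FKV} and, with smaller genus, to
Mati\'c, \"Ozt\"urk, Reyes, Stipsicz and Urz\'ua \cite{MORSU} and Miyazawa
\cite{Mi}. Juh\'asz and Powell \cite{JP} proved that several families of tori in
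$S^4$ are topologically standard and left their smooth types open. The title of a
recent preprint \cite{O} announces a smoothly knotted 2--sphere with knot group
$\Z$. We know that work only by citation, and we do not use it. To our knowledge,
no topologically standard orientable surface of positive genus has been shown to
be smoothly knotted in a closed simply connected definite 4--manifold.

In this paper we construct such surfaces in $\CP$. Our main result,
Theorem~\ref{thm:main}, is that \emph{$\CP$ contains infinitely many smooth tori
which are topologically isotopic to the standard torus and pairwise smoothly
inequivalent}. They remain inequivalent in $\#_n\CP$ for every $n\ge1$.

Following the idea of \cite{FKV}, we build the double branched cover first,
together with its involution. It is assembled from three torus bundles over the
torus and two blow-ups. If one forgets the involution, this is a version of the
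exotic $\CP\#3\CPb$ of Baldridge and Kirk \cite{BK} and of Akhmedov, Baykur and
Park \cite{ABP}. We pass to an infinite family by the method of Fintushel, Park
and Stern \cite{FPS}. What is new is an involution for which three further things
can be proved: the quotient is the standard projective plane, the branch set is a
torus with knot group $\Z$, and that torus is topologically standard. The
construction is given in Section~\ref{sec:2}.

In Section~\ref{sec:3} we compute the knot group and identify the quotient. The
quotients of two of the three pieces are obtained from $S^4$ by surgery on a
2--twist spun knot, and this allows us to cancel the pieces one after another. We
then distinguish the tori by the Seiberg--Witten invariants of the covers. In
Section~\ref{sec:4} we find two surfaces of genus two in the exterior which
determine its equivariant intersection form, and we apply the classification
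theorem of Conway and Powell \cite{CP}.

We do not settle the problem for tori in $S^4$, nor the case $d=1$ left open in
\cite{K}.

\section{Definitions}
\label{sec:2}

A \emph{real manifold} is a compact oriented smooth 4--manifold $Y$ with an
orientation-preserving involution $\iota$ whose fixed set $Y_\R$ is a closed
surface. The quotient $Y/\iota$ is a smooth manifold, and $Y$ is its double cover
branched along $Y_\R$. We write
\[
G(Y)=\pi_1\bigl((Y-Y_\R)/\iota\bigr)
\]
for the knot group of the branch set. Its elements are represented by paths in
$Y-Y_\R$ from a base point $p$ to $p$ or to $\iota p$. We always put $p$ in a
small invariant ball about a fixed point. The corresponding group of the ball is
infinite cyclic, generated by a meridian $m$ of the branch set.

A \emph{real curve} is a closed connected oriented invariant surface $C\subset Y$
such that $\iota$ reverses the orientation of $C$ and $C\cap Y_\R$ is a single
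circle which does not separate $C$. We call this circle the \emph{oval}. If $C$
has genus $g$, then $C/\iota$ is a nonorientable surface with one boundary circle,
homotopy equivalent to a wedge of $g$ circles.

\begin{Lemma}\label{lem:nbhd}
A real curve $C$ of genus $g$ with $C\cdot C=0$ has a tubular neighborhood
$C\times D^2$ on which $\iota(z,w)=(\iota z,\bar w)$. The quotient of this
neighborhood is $\natural_g\,S^1\times B^3$, and it deformation retracts to
$C/\iota$.
\end{Lemma}

\begin{proof}
We need an invariant normal vector field without zeros. The invariant normal
vectors along the oval form a line bundle. It is trivial, because $C\cdot C$ is
even and the zeros of a generic invariant field off the oval occur in pairs.
Choose a nowhere zero section of it. The obstruction to extending this section
lies in the second cohomology of $C/\iota$ relative to its boundary, with
coefficients twisted by the orientation character. This group is $\Z$, and the
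obstruction is $\frac12C\cdot C=0$. The same argument allows us to prescribe the
field on an invariant subsurface which meets the oval in one arc and has connected
complement.

The quotient of $D^2\times D^2$ by complex conjugation is a 4--ball, and the image
of $S^1\times D^2$ is a 3--ball in its boundary. Hence the quotient of
$S^2\times D^2$ is a 4--ball. The same is true after invariant disks centered on
the equator are removed from $S^2$. Now cut $C/\iota$ into a disk along $g$ arcs.
This cuts $(C\times D^2)/\iota$ into a 4--ball along $g$ 3--balls.
\end{proof}

Let $C\subset Y$ and $C'\subset Y'$ be real curves of square zero, and let
$f\colon C\to C'$ be an equivariant orientation-preserving diffeomorphism. The
\emph{real sum} of $Y$ and $Y'$ is obtained by removing the interiors of the two
neighborhoods and gluing the boundaries by $(z,w)\mapsto(f(z),\bar w)$. It is a
real manifold. Its fixed set is obtained by cutting $Y_\R$ and $Y'_\R$ along the
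ovals and gluing both pairs of circles by $f$. In particular, if $Y_\R$ and
$Y'_\R$ are tori in which the ovals are essential, the new fixed set is a torus.

\begin{Lemma}\label{lem:sum}
Let $\gamma_1,\dots,\gamma_g$ be the loops of a spine of $C/\iota$. The quotient
of the real sum is obtained from $Y/\iota\,\#\,Y'/\iota$ by surgery, with some
framings, on $g$ circles representing the elements $\gamma_jf(\gamma_j)^{-1}$.
\end{Lemma}

\begin{proof}
The gluing map extends equivariantly over $C\times D^2$. So the quotient of the
sum is the new boundary component created by joining $Y/\iota\times I$ to
$Y'/\iota\times I$ with a copy of $(C\times D^2)/\iota\times I$. By
Lemma~\ref{lem:nbhd} this attaches one 5--dimensional 1--handle and $g$
2--handles, and the latter are attached along the stated circles.
\end{proof}

We now define two real manifolds $Y^+$ and $Y^-$. Let $\zeta=\exp(i\pi/3)$, let
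$L=\Z[\zeta]$, and let $T=\C/L$. Put
\[
W=T\times\R\big/(z,y+1)\sim(\zeta z,y).
\]
Both $Y^\pm$ are the manifold $\R/\Z\times W$, with coordinates $(s,z,y)$. Its
symplectic form is the sum of $ds\wedge dy$ and the area form of $T$. The
involution is
\begin{equation}\label{eq:iota}
\iota(s,z,y)=(s+y,\ \kappa z,\ -y),\qquad\text{where }\kappa z=\pm\bar z\text{ on }Y^\pm .
\end{equation}
It covers the involution $\tau(z,y)=(\kappa z,-y)$ of $W$. This acts on the fiber
$y=0$ by $\kappa$, and on the fiber $y=\frac12$ by $\rho=\zeta^{-1}\kappa$. Each
of $\kappa$ and $\rho$ interchanges the vectors of some basis of $L$. So each
fixes a single circle in $T$ and has a M\"obius band as quotient. We use the
following basis $e$, $\alpha=e+\kappa e$ of $L$:
\begin{equation}\label{eq:basis}
\begin{array}{llll}
Y^+\colon\quad & e=\zeta^{-1},\quad & \alpha=1, & \rho\alpha=e;\\[2pt]
Y^-\colon & e=\zeta, & \alpha=\zeta+\zeta^2,\quad & \rho e=e,\quad \rho\alpha=3e-\alpha.
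\end{array}
\end{equation}
We write $a$ for the loop in the $s$ direction.

The fixed set of $Y^\pm$ is the torus $\{y=0,\ \kappa z=z\}$. The tori
\[
H=\{s=y=0\},\qquad K=\{z=0\}
\]
are symplectic real curves of square zero, and they meet positively at the origin
and nowhere else. Near the origin of $Y^+$ we use the coordinates $z_1=z$ and
$z_2=s+y/2+iy$, in which $\iota$ is complex conjugation. In both $Y^\pm$ the
function $z_2$ is a normal coordinate along all of $H$.

In $Y^-$, the complement in $T$ of the fixed circle of $\rho$ is an annulus. Let
$c$ be its middle circle, which is parallel to $e$, and put
\[
R=\R/\Z\times c\times\{\tfrac12\}.
\]
This is an invariant Lagrangian torus, disjoint from $H$, $K$ and the fixed set.
Let $\nu R$ be a small open invariant tubular neighborhood. The linear push-offs
$a$ and $e$ and the meridian $\mu$ form a basis of $H_1(\partial\nu R)$. On this
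3--torus $\iota$ is the translation by $\frac12(a+e+\mu)$.

Take three pieces
\[
Y_1=Y^+,\qquad Y_2=Y^--\nu R,\qquad Y_3=Y^+,
\]
with real curves $H_i$ and $K_i$. We will glue $K_i$ to $H_{i+1}$, with indices
modulo 3, in three steps.

First, smooth the double point of $H_1\cup K_1$ equivariantly and symplectically,
using the model $z_1z_2=\delta$ for a small $\delta>0$. Then blow up a point of
$K_1$ with $y=\frac13$ and its image under $\iota$. We get a real manifold $A$
containing a real curve $\Sigma$ of genus two and square zero. The circle
$d=\{|z_1|=|z_2|=\sqrt\delta\}$ divides $\Sigma$ into an $H_1$--half and a
$K_1$--half.

Second, let $B$ be the real sum of $Y_2$ and $Y_3$ along $K_2$ and $H_3$, with the
two origins matched. The punctured tori $H_2$ and $K_3$ join along a circle $d'$
to form a real curve $\Sigma'\subset B$ of genus two and square zero.

Third, choose neighborhoods of $\Sigma$ and $\Sigma'$ as in Lemma~\ref{lem:nbhd}.
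Over the $H_1$--half and the $H_2$--half we take the normal disks to be disks of a
small radius $\epsilon$ in the $z_2$ direction. Choose an equivariant
orientation-preserving diffeomorphism $\Sigma\to\Sigma'$ which takes $d$ to $d'$,
the $H_1$--half to the $K_3$--half, and the $K_1$--half to the $H_2$--half. The
maps on the two halves can be matched along $d$, since the map $-1$ of a punctured
torus interchanges the two fixed points of $\iota$ on its boundary.

\begin{Def}\label{def:Z}
Let $Z^\circ$ be the real sum of $A$ and $B$ along $\Sigma$ and $\Sigma'$. Its
boundary is $\partial\nu R$. Put
\[
\lambda=e-\mu-2\eta a .
\]
The orientation of $\mu$ will be fixed in Lemma~\ref{lem:block}, and the sign
$\eta=\pm1$ in the proof of Proposition~\ref{prop:group}. For $k\in\Z$, let $Z_k$
be obtained from $Z^\circ$ by gluing in $T^2\times D^2$ so that $e+k\lambda$
bounds a disk.
\end{Def}

The translation $\frac12(a+e+\mu)$ extends over this $T^2\times D^2$. The
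extension is free, because $a+e+\mu\not\equiv e+k\lambda\pmod 2$. So $Z_k$ is a
closed real manifold. We write
\[
X_k=Z_k/\iota,\qquad F_k=(Z_k)_\R\subset X_k .
\]
All the ovals along which we have cut are essential in the fixed tori, so $F_k$ is
a torus. The manifold $Z_k$ has Euler characteristic $6$ and signature $-2$.

\section{Diffeomorphism types}
\label{sec:3}

We begin with the knot groups of the pieces, with base points near the origins.
The interior of the M\"obius band $H/\iota$ carries a core loop $u$, and that of
$K/\iota$ carries a core loop $v$. As elements of the knot group, these are well
defined up to inversion and conjugation by a power of $m$.

\begin{Lemma}\label{lem:block}
Let $Y$ be $Y^+$ or $Y^--\nu R$. For suitable choices of $u$, $v$ and the meridian
$m$, these three elements generate $G(Y)$, the element $u^2$ commutes with $m$,
and $v^2=a$ is central. Moreover:
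\begin{enumerate}
\item In $G(Y^+)$ we have $vu^2v^{-1}=um$.
\item In $G(Y^--\nu R)$ the element $v$ commutes with $um$. For one orientation of
$\mu$, we have in the abelianization
\[
a=2v,\qquad e=u+m,\qquad \mu=u-3m .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Regard $a$ and the elements of $L$ as loops in a level $y=y_0$, with $y_0>0$
small. Let $p\in H$ be the point $z=\epsilon e$. Let $u$ be the path in $H$ which
runs straight from $p$ to $e-\epsilon e$, and then along a short segment parallel
to the oval to $\iota p$. Let $m$ be the half circle from $\iota p$ to $p$ through
the region $y>0$. Then
\[
um=e,\qquad u^2=e+\kappa e=\alpha .
\]
Let $v$ be a path in $K$ from $(0,0,y_0)$ to its image which avoids the oval and
satisfies $v^2=a$. The loop $a$ is central, since it is an orbit of a circle
action commuting with $\iota$. In the same way, translation of $z$ in the
direction $\alpha$ is a circle action on the region $|y|<\frac12$ commuting with
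$\iota$. Hence $\alpha$ commutes with $m$.

The levels $y=0$ and $y=\frac12$ give two connected one-sided hypersurfaces in
$(Y-Y_\R)/\iota$. The loops $u$ and $v$ reverse their respective normal
orientations. Cutting along both leaves $T^3\times(0,\frac12)$. So $G(Y)$ is
generated by $a$, $L$, $u$ and $v$, and therefore by $u$, $v$ and $m$.

Sliding a loop $\gamma\in L$ along the path $v$ and applying $\iota$ gives
$v\gamma v^{-1}=\rho\gamma$, provided that the loop does not hit $R$ on the way.
Take $\gamma=\alpha$ in $Y^+$ and $\gamma=e$ in $Y^-$. By \eqref{eq:basis} we get
(1) and the first statement of (2). In $Y^-$ the annulus swept out by $\alpha$
meets $R$ transversely in one point. So we can orient $\mu$ such that, in
homology,
\[
\mu=\alpha-\rho\alpha=2\alpha-3e=u-3m . \qedhere
\]
\end{proof}

Write $u_i$, $v_i$, $m_i$ for these elements of $G(Y_i)$.

\begin{Lemma}\label{lem:glue}
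There are homomorphisms $G(Y_i)\to G(Z^\circ)$ whose images together generate
$G(Z^\circ)$. The images of $m_1$, $m_2$, $m_3$ agree up to inversion. The image
of $v_i$ is conjugate to that of $u_{i+1}^{\pm1}$ by a power of this common
meridian.
\end{Lemma}

\begin{proof}
If $C\subset Y$ is a real curve, then $(C-Y_\R)/\iota$ is a connected submanifold
of codimension two in $(Y-Y_\R)/\iota$. So deleting a neighborhood of $C$ replaces
$G(Y)$ by a group which surjects onto it. The kernel is normally generated by the
normal circle of $C$ at a point off the oval.

The normal circle of $\Sigma$ bounds a punctured exceptional sphere, which misses
the fixed set. It is identified with the normal circle of $\Sigma'$. Van Kampen's
theorem therefore gives homomorphisms from $G(A)=G(Y_1)$ and from $G(B)$ to
$G(Z^\circ)$, whose images generate.

Consider the torus $d\times S^1$ in the gluing hypersurface $\Sigma\times S^1$. On
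the side of $B$, the circle $d\times\{i\}$ is a normal circle of $K_2=H_3$ at a
point off the oval. On the side of $A$, it is
\[
\{(z_1,\ \bar z_1+i\epsilon) : |z_1|=\sqrt\delta\}.
\]
This lies in the half ball $\operatorname{Im}z_1+\operatorname{Im}z_2>0$, which
misses the fixed set. So it is trivial in $G(Y_1)$, and hence in $G(Z^\circ)$. The
same argument as before now gives homomorphisms from $G(Y_2)$ and $G(Y_3)$ to
$G(Z^\circ)$, whose images generate the image of $G(B)$.

Put the base point on $d\times S^1$. In each $Y_i$ this torus lies in a small ball
about the origin. Its quotient carries a meridian of the branch set, which maps to
$m_i^{\pm1}$ for each $i$. Finally, consider the punctured torus along which $K_i$
and $H_{i+1}$ are identified. Lift the core loop of its quotient to the normal
circle bundle, starting on $d\times S^1$. The resulting loop represents a core
loop of $K_i/\iota$ in $G(Y_i)$, and a core loop of $H_{i+1}/\iota$ in
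$G(Y_{i+1})$.
\end{proof}

The next argument is an equivariant form of the commutator argument used in
\cite{BK}.

\begin{Prop}\label{prop:group}
For one choice of $\eta$ and for all $k$, the group $\pi_1(X_k-F_k)$ is generated
by a meridian $m$, and each $v_i$ equals $m^{\pm1}$ in it. For the same $\eta$,
the loop $\lambda$ is null-homotopic in $Z^\circ$.
\end{Prop}

\begin{proof}
We first work in $G(Z^\circ)$, with $m=m_2$. Let $\Gamma_i$ be the subgroup
generated by $u_i$ and $m$, and put $\alpha_i=u_i^2$. By Lemmas~\ref{lem:block}
and~\ref{lem:glue} we have $v_i\in\Gamma_{i+1}$ and $v_i^2=\alpha_{i+1}^{\pm1}$.
So $\alpha_{i+1}$ centralizes $\Gamma_i$.

In particular $\alpha_3$ commutes with $v_1\in\Gamma_2$. It also commutes with
$\alpha_1$, because $\alpha_1$ centralizes $\Gamma_3$. So it commutes with
$v_1\alpha_1v_1^{-1}=u_1m_1$. Since it commutes with $m$, it centralizes
$\Gamma_1$, which contains $v_3$. Therefore
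\[
u_3m_3=v_3\alpha_3v_3^{-1}=\alpha_3=u_3^2 ,
\]
and $u_3=m_3$. It follows that $v_2=m^{\eta}$ for some sign $\eta$. This is the
sign we use in Definition~\ref{def:Z}.

Now $v_2$ commutes with $u_2m$, so $u_2$ commutes with $m$. Thus the image of
$G(Y_2)$ is abelian, and the formulas of Lemma~\ref{lem:block}(2) hold in it. They
give
\[
\lambda=(u_2+m)-(u_2-3m)-4\eta v_2=0 .
\]
This proves the last statement.

The group $G(Z_k)$ is the quotient of $G(Z^\circ)$ by $e+k\lambda$, that is, by
$u_2m$. So $u_2=m^{-1}$ and $v_1=m^{\pm1}$ in $G(Z_k)$. Then
$u_1m_1=v_1\alpha_1v_1^{-1}=u_1^2$, so $u_1=m_1$ and $v_3=m^{\pm1}$.
\end{proof}

In particular $X_k$ and $Z_k$ are simply connected. To find the smooth type of
$X_k$ we need the quotients of the pieces.

\begin{Lemma}\label{lem:quot}
\begin{enumerate}
\item In $\pi_1(Y^+/\iota)$ we have $u^3=1$. Surgery on $Y^+/\iota$ along a circle
representing $v$, with either framing, gives $S^4$.
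\item The manifold $Y_2/\iota$ is $T^2\times D^2$, and $u$, $v$ form a basis of
its fundamental group.
\end{enumerate}
\end{Lemma}

\begin{proof}
Setting $m=1$ in Lemma~\ref{lem:block}(1) gives $v^{-1}uv=u^2$. Since $v^2$ is
central, $u=u^4$.

The level $y=\frac14$ divides $W/\tau$ into two solid tori $V_0$ and $V_1$. They
are neighborhoods of the M\"obius bands $T/\kappa$ and $T/\rho$, and their
meridians are the primitive $(-1)$--eigenvectors of $\kappa$ and $\rho$. These are
$\zeta+\zeta^2$ and $\zeta$ for $Y^+$, and $1$ and $\zeta^2-1$ for $Y^-$. Each
pair is a basis of $L$, so $W/\tau=S^3$. Let $J\subset V_1$ be the image of the
fixed circle of $\rho$.

By \eqref{eq:iota}, the function $2s+y$ defines a map $Y^\pm/\iota\to\R/\Z$. Its
level sets are transverse to the flow in the $s$ direction, so it is a fibration.
The return map $s\mapsto s+\frac12$ is an involution of the fiber. The quotient of
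the fiber by this involution is $W/\tau$, and the fixed points are those lying
over $J$. So $Y^\pm/\iota$ is the mapping torus of the covering involution of the
double cover of $S^3$ branched along $J$. The circle $\{z=0,\ y=\frac12\}/\iota$
represents $v$, and it is the section through a fixed point.

By Zeeman \cite{Z}, the exterior of this section is the exterior of the 2--twist
spin of $J$. So the two surgeries on it give $S^4$ and the Gluck twist of $S^4$
along this 2--knot. Gordon \cite{Gor} proved that the Gluck twist along a twist
spun knot is diffeomorphic to $S^4$. This proves (1).

In $Y^-$, the torus $R/\iota$ lies over the core of $V_1$. The exterior of this
core in $S^3$ is a solid torus, namely $V_0$ with a collar. In it $J$ is isotopic
to the curve of class $\zeta$ on $\partial V_0$. Since the meridian of $V_0$ has
class $1$, the knot $J$ is a core of this solid torus. So $Y_2/\iota$ is the
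mapping torus of the rotation by $\pi$ of a solid torus about its core, which is
$T^2\times D^2$. Its group $\Z^2$ is generated by $u$ and $v$ by
Lemma~\ref{lem:block}.
\end{proof}

\begin{Prop}\label{prop:ambient}
If $k$ is divisible by $3$, then $X_k$ is diffeomorphic to $\CPb$, the torus $F_k$
is null-homologous, and $\pi_1(X_k-F_k)\cong\Z$.
\end{Prop}

\begin{proof}
We use throughout that homotopic circles in a 4--manifold are isotopic. Fill in
the boundary of $Y_2$ before forming the sums, and write $B_k$ for the resulting
closed manifold in place of $B$. In $\pi_1(Y_2/\iota)$ the filling curve
$e+k\lambda$ is the primitive element $u_2-4\eta kv_2$. So the quotient of the
filled piece is a union of two copies of $T^2\times D^2$ whose meridians are part
of a basis of $H_1(T^3)$. It is therefore $S^1\times S^3$, with generator $v_2$,
and $u_2=v_2^{4\eta k}$.

By Lemma~\ref{lem:sum}, $B_k/\iota$ is obtained from
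$S^1\times S^3\,\#\,Y_3/\iota$ by surgery on $v_2u_3^{\pm1}$. This circle can be
taken to cross a nonseparating 3--sphere of the first summand once. So the surgery
cancels that summand, whatever the framing. Hence $B_k/\iota\cong Y_3/\iota$, with
$v_2=u_3^{\mp1}$. Since $u_3^3=1$ and $3$ divides $k$, the loop $u_2$ is
null-homotopic in $B_k/\iota$.

We have $A/\iota=Y_1/\iota\,\#\,\CPb$. By Lemma~\ref{lem:sum} again, $X_k$ is
obtained from
\[
Y_1/\iota\ \#\ Y_3/\iota\ \#\ \CPb
\]
by surgery on circles representing $v_1u_2^{\pm1}$ and $v_3u_1^{\pm1}$. The first
circle is isotopic to $v_1$. By Lemma~\ref{lem:quot}, surgery on it turns the
first summand into $S^4$. After this surgery $u_1$ is null-homotopic, so the
second circle is isotopic to $v_3$. Surgery on it turns the second summand into
$S^4$. Thus $X_k\cong\CPb$.

The signature formula $\sigma(Z_k)=2\sigma(X_k)-\frac12F_k\cdot F_k$ gives
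$F_k\cdot F_k=0$. Since $X_k$ is definite, $F_k$ is null-homologous. So
$H_1(X_k-F_k)\cong\Z$, and the knot group is cyclic by
Proposition~\ref{prop:group}.
\end{proof}

For a closed simply connected 4--manifold $Z$ with $b^+=1$, let $N(Z)$ be the
largest absolute value of a Seiberg--Witten invariant of $Z$, taken over all
spin$^c$ structures and both chambers. It is finite: for a fixed metric and
generic perturbation only finitely many moduli spaces are nonempty, and crossing a
wall changes an invariant by at most one. It depends only on the diffeomorphism
type, and $N(Z\#\CPb)=N(Z)$ by the blow-up formula \cite{FS2}.

\begin{Thm}\label{thm:smooth}
The numbers $N(Z_k)$ tend to infinity with $|k|$. Consequently there is an
infinite set $I\subset3\Z$ such that, for every $r\ge0$, the pairs
$(X_k\#r\CPb,F_k)$ with $k\in I$ are mutually nondiffeomorphic, and none of these
tori is smoothly standard.
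\end{Thm}

\begin{proof}
Since $Z_0$ is simply connected, $H_1(Z^\circ)$ is generated by the filling curve
$e$. By Lemmas~\ref{lem:sum} and~\ref{lem:quot}, $Z^\circ/\iota$ is obtained by
three surgeries on circles from a connected sum with $b_1\ge4$. So
$b_1(Z^\circ)\ge b_1(Z^\circ/\iota)\ge1$, and $H_1(Z^\circ)\cong\Z$. The curve
$\lambda$ is null-homologous by Proposition~\ref{prop:group}. Thus the core torus
of the filling is null-homologous in every $Z_k$, and $Z_k$ is the result of $1/k$
surgery along $\lambda$ on the core torus of $Z_0$.

Let $Z_\infty$ be the filling of $Z^\circ$ along $\lambda$. It has $b_1=1$, Euler
characteristic $6$ and signature $-2$, so $b^+(Z_\infty)=2$. The manifold
$Z^\circ\cup\nu R$ is symplectic by Gompf's theorem \cite{Gom}. We apply that
theorem first to $K_2$ and $H_3$, in the relative form which makes $\Sigma'$
symplectic, and then to $\Sigma$ and $\Sigma'$. Each time we rescale one of the
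forms to match the areas. The torus $R$ stays Lagrangian. Since
$-\lambda=\mu-(e-2\eta a)$, the manifold $Z_\infty$ is obtained by a Luttinger
surgery on $R$. So it has a symplectic form $\omega$ for which the new core torus
$R_\infty$ is Lagrangian \cite{ADK}.

Let $\mathfrak s$ be the canonical spin$^c$ structure of $Z_\infty$. Taubes
\cite{T1,T2} proved that $SW(Z_\infty,\mathfrak s)=\pm1$, and that
$SW(Z_\infty,\mathfrak s')=0$ for every $\mathfrak s'\ne\mathfrak s$ with
$c_1(\mathfrak s')\cdot[\omega]=c_1(\mathfrak s)\cdot[\omega]$. The extensions of
$\mathfrak s|_{Z^\circ}$ to $Z_\infty$ differ from $\mathfrak s$ by multiples of
$[R_\infty]$, and $\omega$ vanishes on this class. So the sum of their invariants
is $\pm1$.

The structure $\mathfrak s|_{Z^\circ}$ is trivial on the boundary, and it has a
unique extension $\mathfrak s_k$ to $Z_k$. The formula of Morgan, Mrowka and
Szab\'o \cite{MMS} says that the sum of the invariants over all extensions is a
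linear function of the filling curve. For $b^+=1$ it holds in corresponding
chambers; see \cite[Section~2]{FPS}. Hence
\[
SW(Z_k,\mathfrak s_k)=SW(Z_0,\mathfrak s_0)\pm k ,
\]
and $N(Z_k)\ge|k|-N(Z_0)$.

Choose $I\subset3\Z$ so that the numbers $N(Z_k)$, $k\in I$, are distinct and
differ from $N(S^2\times S^2\#2\CPb)$. The double cover of $X_k\#r\CPb$ branched
along $F_k$ is $Z_k\#2r\CPb$. For the standard torus it is
$S^2\times S^2\#(2r+2)\CPb$. A diffeomorphism of pairs lifts to these covers, so
the result follows.
\end{proof}

\section{Homeomorphism types}
\label{sec:4}

Let $F$ be a torus with knot group $\Z$ in a closed simply connected oriented
4--manifold $X$. Let $Q$ be its exterior and put $\Lambda=\Z[t,t^{-1}]$. The
module $H_2(Q;\Lambda)$ carries the equivariant intersection form
$\langle\ ,\ \rangle$. We use the following results of Conway and Powell
\cite{CP}.

\begin{enumerate}
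\item[(a)] The module $H_2(Q;\Lambda)$ is free of rank $b_2(X)+2$. A matrix of the
form presents $H_1(\partial Q;\Lambda)\cong(\Lambda/(t-1))^2$, so its determinant
is $(t-1)^2$ times a unit.
\item[(b)] For the standard torus, the form is the sum of the intersection form of
$X$ and
\[
\mathcal H=\begin{pmatrix}0&t-1\\ t^{-1}-1&0\end{pmatrix}.
\]
\item[(c)] If two such tori in $X$ have isometric forms, then an
orientation-preserving homeomorphism of $X$ takes one to the other
\cite[Theorem~1.4]{CP}.
\end{enumerate}

Fix $k\in3\Z$, and let $Q$ be the exterior of $F_k$ in $X_k$. We write
$\ell\colon H_1(Q)\to\Z$ for the linking number with $F_k$. A closed connected
oriented surface in $Q$ on which $\ell$ vanishes lifts to the infinite cyclic
cover. It thus defines an element of $H_2(Q;\Lambda)$, up to a power of $t$.

\begin{Lemma}\label{lem:twin}
There are embedded oriented surfaces $S_1,S_2\subset Q$ of genus two, with trivial
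normal bundles, on which $\ell$ vanishes. They meet transversely in two points. A
loop which goes from one of these points to the other in $S_2$ and returns in
$S_1$ has $\ell=\pm1$.
\end{Lemma}

\begin{proof}
We construct the surfaces in $Z_k-(Z_k)_\R$, each disjoint from its image under
$\iota$, and then project them to $Q$.

Consider a level $y=y_0$ of $Y_i$ with $0<|y_0|\le\frac14$, and remove from it a
neighborhood of $K_i$. What remains is $\R/\Z\times T^\circ$, where $T^\circ$ is
$T$ minus a disk about $0$. Every loop in it has even linking number, because it
is a loop in the double cover. By Proposition~\ref{prop:group} we have
$\ell(a)=2\ell(v_i)=\pm2$. So there is a map $g\colon T^\circ\to\R/\Z$ such that
$\ell$ vanishes on the graph of $g$. We can take $g$ equal to any given constant
near the boundary. Call such a graph a \emph{corrected torus}. The field
$\partial/\partial s$ is nowhere tangent to it.

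Write $\Sigma=\Sigma_1\cup\Sigma_0\cup\Sigma_2$. Here $\Sigma_0$ is a small
invariant annulus about $d$ containing the smoothing region, $\Sigma_1$ lies in
$H_1$ and is identified with a part of $K_3$, and $\Sigma_2$ lies in $K_1$ and is
identified with a part of $H_2$. Insert a collar $\Sigma\times S^1\times[-1,1]$
along the gluing hypersurface, with the side of $A$ at $-1$ and the side of $B_k$
at $1$. On it, $\iota(z,w,r)=(\iota z,\bar w,r)$. Let $h\colon\Sigma_0\to[-1,1]$
be an invariant projection of the annulus, equal to $-1$ on $\partial\Sigma_1$ and
to $1$ on $\partial\Sigma_2$.

For $S_1$, start with the annulus
\[
\{(z,i,h(z)) : z\in\Sigma_0\}.
\]
Its boundary circles lie in the level $y=\epsilon$ of $Y_1$ and in the level
$y=-\epsilon$ of $Y_2$. Cap them off with corrected tori in these levels. These do
not enter the open neighborhoods of $\Sigma$ and $\Sigma'$ that were removed. The
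surface $\iota S_1$ uses $w=-i$ and the opposite levels, so it is disjoint from
$S_1$. The rotation field of the coordinate $w$ on the annulus extends by
multiples of $\partial/\partial s$ on the caps. This gives a normal field without
zeros.

For $S_2$, choose an arc $\beta\colon[-1,1]\to\Sigma$ which projects to an
embedded arc in the interior of $\Sigma/\iota$. We require that $\beta(-1)$ is a
point of $\Sigma_2\subset K_1$ with $y=\frac14$, that $\beta(1)$ is a point of
$\Sigma_1\subset K_3$ with $y=\pm\frac14$, and that $\beta$ crosses $\Sigma_0$
once, with $h$ strictly decreasing. Start with the tube
\[
\{(\beta(r),w,r) : w\in S^1,\ -1\le r\le1\}.
\]
Its boundary circles are normal circles of $K_1$ and $K_3$. Cap them off with
corrected tori in the corresponding levels of $Y_1$ and $Y_3$. Again $S_2$ is
disjoint from $\iota S_2$. We may take $\beta$ transverse to $\partial/\partial s$
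at both ends. Then a normal field of $\beta$ in $\Sigma$ extends by
$\pm\partial/\partial s$ to a normal field of $S_2$ without zeros.

The homology of each $S_j$ is carried by its two corrected tori, so $\ell$
vanishes on it. The corrected tori of $S_2$ lie in different levels from those of
$S_1$ and $\iota S_1$. In the collar there is exactly one $r_0$ with
$z_0=\beta(r_0)\in\Sigma_0$ and $h(z_0)=r_0$. So $S_2$ meets $S_1$ transversely in
the single point $(z_0,i,r_0)$, and it meets $\iota S_1$ transversely in the
single point $(z_0,-i,r_0)$.

Go from the first point to the second along a half circle of the tube. Then
continue in $\iota S_1$, along an arc of the circle $h^{-1}(r_0)$, to the point
$(\iota z_0,-i,r_0)=\iota(z_0,i,r_0)$. This path lies in the invariant torus
$h^{-1}(r_0)\times S^1\times\{r_0\}$, and it makes half a turn around one of the
four fixed points of that torus. Its projection to $Q$ is therefore a meridian of
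$F_k$.
\end{proof}

\begin{Prop}\label{prop:form}
The equivariant intersection form of $Q$ is isometric to $\mathcal H\oplus(-1)$.
\end{Prop}

\begin{proof}
Let $x_1,x_2\in H_2(Q;\Lambda)$ be given by lifts of $S_1$ and $S_2$. Since $S_j$
is embedded with trivial normal bundle, $\langle x_j,x_j\rangle=0$. Since $X_k$ is
definite, $S_j$ is null-homologous in $X_k$. Setting $t=1$ turns the equivariant
form into the ordinary intersection number, so
\begin{equation}\label{eq:div}
\langle x,x_j\rangle\in(t-1)\Lambda\qquad\text{for all }x\in H_2(Q;\Lambda).
\end{equation}
In particular the two points of $S_1\cap S_2$ have opposite signs. By
Lemma~\ref{lem:twin} their group elements differ by $t^{\pm1}$. After multiplying
$x_1$ by a unit, we get $\langle x_1,x_2\rangle=t-1$. So $x_1$ and $x_2$ span a
free submodule with form $\mathcal H$.

By \eqref{eq:div}, every $x$ can be made orthogonal to both $x_j$ by subtracting a
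unique $\Lambda$--linear combination of them. So $\mathcal H$ is an orthogonal
direct summand. Its complement is projective of rank one by (a), and hence free,
because $\Lambda$ is a unique factorization domain. Comparing determinants with
(a), the form on the complement is given by a unit of $\Lambda$ which is fixed by
$t\mapsto t^{-1}$. This unit is $\pm1$. Setting $t=1$ shows that it is $-1$, since
$X_k$ is negative definite.
\end{proof}

\begin{Thm}\label{thm:main}
There are infinitely many smoothly embedded tori in $\CP$ with the following
properties. Each is topologically isotopic to the standard torus. No
diffeomorphism of $\CP$ takes one of them to another, or to the standard torus.
Both statements remain true for the same tori in $\#_n\CP$, for every $n\ge1$.
\end{Thm}

\begin{proof}
The statement does not depend on the orientation of the ambient manifold. So we
work in $X=\#_n\CPb$, which is $X_k\#(n-1)\CPb$ by
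Proposition~\ref{prop:ambient}. Take the tori $F_k$ with $k\in I$. The smooth
statement is Theorem~\ref{thm:smooth}.

By Proposition~\ref{prop:form}, the exterior of $F_k$ in $X$ has the form
$\mathcal H\oplus n(-1)$. By (b) and (c), an orientation-preserving homeomorphism
$\Phi$ of $X$ takes the standard torus to $F_k$. Every isometry of $H_2(X)$ is a
signed permutation. It is therefore induced by a diffeomorphism which is the
identity on a ball containing the standard torus. Composing with such a
diffeomorphism, we may assume that $\Phi$ acts trivially on $H_2(X)$. Then $\Phi$
is topologically isotopic to the identity, by the theorem of Perron and Quinn
\cite{Pe,Q}.
\end{proof}

\begin{Rmk}
The summand $\CPb$ of the quotient comes from the pair of blow-ups which lowers the
square of $\Sigma$ from $2$ to $0$. To detect a topologically standard torus in
$S^4$ by the smooth type of its double branched cover, one would need an exotic
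$S^2\times S^2$ carrying an involution with quotient $S^4$. Our construction does
not provide one. See Baykur \cite{Ba} for recent progress on small exotic
manifolds of signature zero.
\end{Rmk}

\begin{thebibliography}{99}

\bibitem{ABP} A Akhmedov, R\,\.I Baykur, B\,D Park, \emph{Constructing infinitely
many smooth structures on small 4--manifolds}, J. Topol. 1 (2008) 409--428

\bibitem{ADK} D Auroux, S\,K Donaldson, L Katzarkov, \emph{Luttinger surgery along
Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann.
326 (2003) 185--203

\bibitem{BK} S Baldridge, P Kirk, \emph{A symplectic manifold homeomorphic but not
diffeomorphic to $\CP\#3\CPb$}, Geom. Topol. 12 (2008) 919--940

\bibitem{Ba} R\,\.I Baykur, \emph{Small exotic 4--manifolds with signature zero},
arXiv:2611.39081

\bibitem{CO} A Conway, P Orson, \emph{Locally flat simple spheres in $\CP$}, Bull.
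Lond. Math. Soc. 57 (2025)

\bibitem{CP} A Conway, M Powell, \emph{Embedded surfaces with infinite cyclic knot
group}, Geom. Topol. 27 (2023) 739--821

\bibitem{Fi} S Finashin, \emph{Knotting of algebraic curves in $\CP$}, Topology 41
(2002) 47--55

\bibitem{FKV} S Finashin, M Kreck, O Viro, \emph{Non-diffeomorphic but
homeomorphic knottings of surfaces in the 4--sphere}, Lecture Notes in Math. 1346,
Springer (1988) 157--198

\bibitem{FPS} R Fintushel, B\,D Park, R\,J Stern, \emph{Reverse engineering small
4--manifolds}, Algebr. Geom. Topol. 7 (2007) 2103--2116

\bibitem{FS2} R Fintushel, R\,J Stern, \emph{Immersed spheres in 4--manifolds and
the immersed Thom conjecture}, Turkish J. Math. 19 (1995) 145--157

\bibitem{FS} R Fintushel, R\,J Stern, \emph{Surfaces in 4--manifolds}, Math. Res.
Lett. 4 (1997) 907--914

\bibitem{Gom} R\,E Gompf, \emph{A new construction of symplectic manifolds}, Ann.
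of Math. 142 (1995) 527--595

\bibitem{Gor} C\,McA Gordon, \emph{Knots in the 4--sphere}, Comment. Math. Helv.
51 (1976) 585--596

\bibitem{HS} N\,R Hoffman, N\,S Sunukjian, \emph{Null-homologous exotic surfaces
in 4--manifolds}, Algebr. Geom. Topol. 20 (2020) 2677--2685

\bibitem{JP} A Juh\'asz, M Powell, \emph{Examples of topologically unknotted
tori}, Trans. Amer. Math. Soc. Ser. B 11 (2024)

\bibitem{K} H\,J Kim, \emph{Modifying surfaces in 4--manifolds by twist spinning},
Geom. Topol. 10 (2006) 27--56

\bibitem{KR} H\,J Kim, D Ruberman, \emph{Topological triviality of smoothly
knotted surfaces in 4--manifolds}, Trans. Amer. Math. Soc. 360 (2008) 5869--5881

\bibitem{MORSU} G Mati\'c, F \"Ozt\"urk, J Reyes, A\,I Stipsicz, G Urz\'ua,
\emph{An exotic $5\R\mathbf P^2$ in the 4--sphere}, preprint (2023)

\bibitem{Mi} J Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in
4--manifolds and exotic $P^2$--knots}, arXiv:2312.02041

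\bibitem{MMS} J\,W Morgan, T\,S Mrowka, Z Szab\'o, \emph{Product formulas along
$T^3$ for Seiberg--Witten invariants}, Math. Res. Lett. 4 (1997) 915--929

\bibitem{O} OpenAI, \emph{A smoothly knotted two-sphere with infinite cyclic knot
group}, preprint (2026), as cited in R Torres, \emph{Some constructions of
nonorientable 4--manifolds}, arXiv:2607.15062

\bibitem{Pe} B Perron, \emph{Pseudo-isotopies et isotopies en dimension quatre
dans la cat\'egorie topologique}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986) 381--408

\bibitem{Q} F Quinn, \emph{Isotopy of 4--manifolds}, J. Differential Geom. 24
(1986) 343--372

\bibitem{T1} C\,H Taubes, \emph{The Seiberg--Witten invariants and symplectic
forms}, Math. Res. Lett. 1 (1994) 809--822

\bibitem{T2} C\,H Taubes, \emph{More constraints on symplectic forms from
Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995) 9--13

\bibitem{To} R Torres, \emph{Smoothly knotted and topologically unknotted
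nullhomologous surfaces in 4--manifolds}, Ann. Inst. Fourier 73 (2023)

\bibitem{Z} E\,C Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. 115
(1965) 471--495

\end{thebibliography}

\end{document}
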